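\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\ii}{\mathrm{i}}

\title{Polynomial-time learning of mixtures of linear non-Gaussian models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mixtures of independent component models describe populations made up of
unobserved classes, each with its own linear non-Gaussian structural equation
model. Such mixtures are usually fitted by local search. To our knowledge, no
method with polynomial bounds on sample size and running time is known, even
for two overlapping classes. In this paper, we give such a method in the
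framework of smoothed analysis, where arbitrary means and mixing matrices
receive a small random perturbation. For $p$ observed variables, the number of
classes may be any fixed power of $p$. Each class may have up to $p^{2-\gamma}$
sources, for any fixed $\gamma>0$, and the source distributions are unknown and
only subject to a moment bound. The classes need not be separated. Our approach
rests on the rank constraints that linearity imposes on cumulants of all
orders. We use them to build, from moments of two different orders, a matrix
pencil whose rank drops sharply at the values of the weighted characteristic
functions of the classes.
\end{abstract}

\section{Introduction}

Linear models with independent non-Gaussian errors are a standard tool in
source separation and causal discovery. They express a random vector
$X=(X_1,\ldots,X_p)$ as a linear transformation of independent sources, and
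under mild conditions this transformation can be estimated in polynomial time
\citep{FJK,GVX}. Many data sets, however, pool subpopulations that are governed
by different mechanisms. If the class label $Y$ is not recorded, one is led to
the model
\begin{equation}\label{eq:model}
\pr(Y=j)=w_j,\qquad X=\mu_j+B_j\eta_j\ \text{ given } Y=j,\qquad (j=1,\ldots,k),
\end{equation}
where each vector $\eta_j$ has independent components with unknown
distributions. This is the mixture of independent component models of
\citet{LLS}. \citet{SH} use it for causal discovery with latent classes.

In practice, \eqref{eq:model} is fitted by local optimization, without a
guarantee of finding the true parameters. The problem we address is whether the
model can be learned with polynomially many observations and operations. Some
restriction is necessary. A class can be split in two by writing one of its
source distributions as a mixture, and already for Gaussian sources the sample
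size must grow exponentially with $k$ in the worst case \citep{MV}. We adopt the
usual remedy of smoothed analysis \citep{ST}: the parameters are chosen
arbitrarily and then perturbed by noise of inverse polynomial size.

Known efficient methods rely on structure that \eqref{eq:model} does not have.
Clustering methods need separated means \citep{HL}. Multi-view methods need
known groups of coordinates that are independent within every class
\citep{AHK,BCMV}. \citet{GHK} learn smoothed mixtures with general covariance
matrices when $k=O(p^{1/2})$, but the classes must be Gaussian. Decompositions
into powers of polynomials allow more classes and apply to centred Gaussians
\citep{GKS,BHKX}. The decomposition of \citet{BGKS} requires each summand to
depend on far fewer than $p$ linear forms. The work closest to ours is that of
\citet{SUR}, who obtain identifiability results for mixtures of independent
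component models from the dimensions of their moment varieties. For moments of a
given order, they can treat many more classes than we can. Identifiability
alone, however, gives neither an efficient way to solve the moment equations nor
a bound on the effect of sampling error.

Our starting point is the idea behind the goodness-of-fit tests of \citet{SD}.
In a single linear model, the cumulants of all orders are built from the same
columns of the mixing matrix. Matrices formed from them therefore have rank at
most the number of sources, even when several orders are combined, and this can
be checked through singular values. \citet{SD} do not consider mixtures, for
which their constraints generally fail. Mixing is linear in the moments, and the
moments contain products of covariances, which have high rank.

In this paper, we show that the rank constraints within the classes nevertheless
suffice to take the mixture apart. For suitably arranged moment matrices, they
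imply that everything depending on the higher cumulants of a class has much
smaller rank than the products of its covariances. Comparing two orders then
reveals the weight of the class as an eigenvalue of high multiplicity. Away from
the origin, the same comparison reveals its weighted characteristic function.
The main result, Theorem~\ref{thm:main}, states that for $k\le p^c$, with any
fixed $c$, the weights and class-specific moments of a smoothed model
\eqref{eq:model} can be estimated in polynomial time. Theorem~\ref{thm:mixing}
adds the mixing matrices when the sources are non-Gaussian.

Several tools come from elsewhere. The use of groups of variables of unequal
sizes to limit the rank of products is taken from the circuit lower bounds of
\citet{LST}, and related unbalanced matrices appear in \citet{GHK} and
\citet{GKS}. Differentiating the characteristic function away from the origin is
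due to \citet{Yeredor} and was developed by \citet{GVX}. Our bound for random
singular values follows the leave-one-out approach of \citet{BCMV}; see
\citet{BEGSSV} for sharper results on related matrices.

\section{Preliminaries}

\subsection{Mixtures of Linear Models}

We fix constants $c\ge1$ and $0<\gamma\le 1$, and an integer $r\ge2$, the
highest order of the moments to be estimated. In \eqref{eq:model}, the matrix
$B_j$ has columns $b_{j1},\ldots,b_{js_j}\in\mathbb{R}^p$, and we assume
throughout that
\[
k\le p^c,\qquad p\le s_j\le p^{2-\gamma}.
\]
A linear structural equation model with $l$ latent confounders corresponds to
$s_j=p+l$. The sources $\eta_{jl}$ have mean zero and variance one, so class $j$
has covariance matrix $\Sigma_j=B_jB_j^T$. We write $[k]=\{1,\ldots,k\}$.

A single number $L\ge p$ bounds all quantities on which the cost may depend
polynomially. The constant $D$ in the next definition is given in
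\eqref{eq:constants}.

\begin{definition}
The model is $L$-bounded if $w_j\ge1/L$, all entries of $\mu_j$ and $B_j$ have
absolute value at most $L$, and $E|\eta_{jl}|^D\le L$ for all $j$ and $l$. An
$L$-smoothed model arises from an arbitrary $L$-bounded model by adding
independent $\mathcal N(0,\rho^2)$ variables to all entries of the $\mu_j$ and
$B_j$, where $1/L\le\rho\le1$.
\end{definition}

The observations are independent draws from the perturbed model, whose
parameters are the target of estimation. All constants, including those in
$O(1)$ and those denoted by $K_0,K_1,\ldots$, depend only on $c$, $\gamma$ and
$r$. We always assume that $p$ exceeds a sufficiently large constant $p_0$.
Running time counts arithmetic operations and evaluations of the exponential
function, and singular value decompositions are charged polynomial cost.

\subsection{Flattenings and Singular Values}

If the modes of a tensor are divided into row modes and column modes, its
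entries form a matrix, called a flattening. When one kind of mode is absent, the
flattening has rank at most one. Up to the order of rows and columns, the
flattening of a tensor product is the Kronecker product of the flattenings of
its factors, so their ranks multiply.

We write $\|A\|$ for the spectral norm of a complex matrix, $A^*$ for its
conjugate transpose, $\sigma_d(A)$ for its $d$th largest singular value, and
$\smin(A)=\min_{\|v\|=1}\|Av\|$. Interlacing of singular values gives the
following fact.

\begin{lemma}\label{lem:restrict}
Let $A\in\mathbb C^{d\times d}$, and let $\mathcal U,\mathcal V\subseteq\mathbb
C^d$ be subspaces of codimension at most $e<d/2$. There are matrices $U$ and $V$
with the same number, at least $d-2e$, of orthonormal columns in $\mathcal U$
and $\mathcal V$, respectively, such that $\smin(U^*AV)\ge\smin(A)$.
\end{lemma}

\subsection{Parametrization of the Derivatives}

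Let $\phi(x)=E\{\exp(\ii x^TX)\}$, let $\phi_j$ be the characteristic function
of class $j$, and put
\[
z_j=z_j(x)=w_j\phi_j(x),\qquad\text{so that}\qquad \phi=z_1+\cdots+z_k.
\]
Our aim is to compute the summands from the derivatives of the sum. Near the
origin, let $\psi_j=\log\phi_j$. Its derivatives at zero are the cumulants of
class $j$, up to powers of $\ii$.

\begin{lemma}\label{lem:param}
Consider an $L$-bounded model and $\|x\|\le L^{-K_0}$, with $K_0$ sufficiently
large. Then $1/(2L)\le|z_j|\le1$, and for $1\le d\le D$ the entries of
$\nabla^d\psi_j(x)$ are bounded by $L^{O(1)}$. For $d\ge2$, every flattening of
$\nabla^d\psi_j(x)$ has rank at most $s_j$. Moreover,
\begin{equation}\label{eq:partition}
\partial_{u_1}\cdots\partial_{u_d}\phi
=\sum_{j=1}^k z_j\sum_{\pi}\ \prod_{\beta\in\pi}
\Big\{\Big(\prod_{e\in\beta}\partial_{u_e}\Big)\psi_j\Big\},
\end{equation}
where $\pi$ ranges over the partitions of $[d]$.
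\end{lemma}

\begin{proof}
We have $|\phi_j(x)|\ge1-x^T\Sigma_jx/2\ge1/2$. If $f_{jl}$ is the
characteristic function of $\eta_{jl}$, then
$\phi_j(x)=\exp(\ii\mu_j^Tx)\prod_lf_{jl}(b_{jl}^Tx)$. Hence each factor has
modulus at least $1/2$, and
\begin{equation}\label{eq:cumulants}
\nabla^d\psi_j(x)=\sum_{l=1}^{s_j}(\log f_{jl})^{(d)}(b_{jl}^Tx)\;b_{jl}^{\otimes d},
\qquad(d\ge2),
\end{equation}
with the additional term $\ii\mu_j$ if $d=1$. This gives the rank bound. The
coefficients are fixed polynomials in the ratios $f_{jl}^{(e)}/f_{jl}$, $e\le
d$, which are bounded by $2L$. Finally, \eqref{eq:partition} is the chain rule
for $\phi_j=\exp(\psi_j)$.
\end{proof}

At $x=0$, equation \eqref{eq:cumulants} is the decomposition that underlies
Theorems 1 and 2 of \citet{SD}.

\section{Algebraic Structure of the Moments}

\subsection{Rank Conditions within a Class}

Set
\begin{equation}\label{eq:constants}
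t=\lceil400c/\gamma\rceil,\quad a=t(2t+1),\quad D=\max(16a,r+1),\quad
g=\lfloor p^{\gamma/100}\rfloor,\quad m=\lfloor p^{1-\gamma/4}\rfloor.
\end{equation}
Here $t$, $a$ and $D$ are constants, whereas $g$ and $m$ grow with $p$. For
$p\ge p_0$,
\begin{equation}\label{eq:sizes}
8mg^{19}<p,\qquad g^{44}\le m,\qquad s_j\le m^2g^{-4},\qquad k^2\le p^{2c}\le g^t.
\end{equation}
For each level $h\in[4]$, let $m_h=mg^{6(h-1)}$. Fix eight disjoint sets
$S_h,T_h\subseteq[p-1]$ with $|S_h|=m_h$ and $|T_h|=gm_h$. The last coordinate
belongs to none of them.

To level $h$ we assign $a$ modes whose indices range over $S_h$ and $a$ modes
whose indices range over $T_h$. At odd levels, the $T_h$-modes are row modes and
the $S_h$-modes are column modes. At even levels, the roles are reversed. For
$H\subseteq[4]$, let $M_H=M_H(x)$ be the flattening of $\nabla^{2a|H|}\phi(x)$
with the modes of the levels in $H$. We use only $M_{12}$, $M_{34}$ and
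$M_{1234}$. Their entries are the weighted moments
$E\{X_{u_1}\cdots X_{u_d}\exp(\ii x^TX)\}$ of order $d=4a$ or $d=8a$. By
\eqref{eq:partition},
\[
M_H=\sum_{j=1}^kz_j\sum_\pi M_j^\pi,
\]
where $\pi$ ranges over the partitions of the modes, and $M_j^\pi$ is the
flattening of the corresponding product of derivatives of $\psi_j$.

Call a block of $\pi$ a \emph{proper pair} if it consists of one row mode and
one column mode of the same level. Let $u(\pi)$ be the number of modes that are
not in proper pairs. Each such mode lowers the rank bound by a factor of $g$.

\begin{lemma}\label{lem:rank}
In the setting of Lemma~\ref{lem:param},
$\rank(M_j^\pi)\le g^{-u(\pi)}\prod_{h\in H}m_h^a$.
\end{lemma}

\begin{proof}
Give a mode of level $h$ the weight $m_h^{1/2}$ if it lies in a proper pair, and
$m_h^{1/2}/g$ otherwise. The asserted bound is the product of all weights, and
each weight is at least $m^{1/2}/g\ge1$. It suffices to show that the rank
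contributed by a block is at most the product of the weights of its modes.

A block without row modes or without column modes contributes at most one. A
proper pair of level $h$ contributes at most $m_h$. A row mode and a column mode
from two levels $h<h'$ contribute at most $gm_h\le(m_hm_{h'})^{1/2}g^{-2}$. Any
remaining block of size three has a single mode on one side, so it contributes
at most $mg^{19}\le(m^{1/2}/g)^3$. By Lemma~\ref{lem:param}, a larger block
contributes at most $s_j\le(m^{1/2}/g)^4$.
\end{proof}

The terms with $u(\pi)=0$ can be summed explicitly. Let $\Gamma_{jh}(x)$ be the
$T_h\times S_h$ submatrix of $\nabla^2\psi_j(x)$. Let $\mathrm{Sym}$ be the
orthogonal projection onto the symmetric tensors in $(\mathbb
C^{S_h})^{\otimes a}$. Summing over the $a!$ matchings at level $h$ gives
$\Theta_{jh}=a!\,\Gamma_{jh}(x)^{\otimes a}\,\mathrm{Sym}$ for odd $h$, and the
transpose of this matrix for even $h$. Therefore,
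\begin{equation}\label{eq:top}
\sum_{\pi:\,u(\pi)=0}M_j^\pi=\bigotimes_{h\in H}\Theta_{jh}.
\end{equation}

\subsection{Rank Conditions across Classes}

We compare the two matrices
\[
P=M_{12}\otimes M_{34},\qquad Q=M_{1234},
\]
which have the same format. By \eqref{eq:top}, the matrix
$\Theta_j=\Theta_{j1}\otimes\cdots\otimes\Theta_{j4}$ enters $P$ with
coefficient $z_j^2$ and $Q$ with coefficient $z_j$. It thus cancels from
$P-\lambda Q$ exactly when $\lambda=z_j$. To detect the cancellation, we need to
tell the classes apart. A condition on their covariance matrices is enough.

\begin{definition}
An $L$-bounded model is $L$-regular if, for each $h\in[4]$, the block matrix
\[
A_h(x)=\big(\Gamma_{1h}(x)^{\otimes t}\ \cdots\ \Gamma_{kh}(x)^{\otimes t}\big)
\]
satisfies $\smin\{A_h(0)\}\ge1/L$. Here $-\Gamma_{jh}(0)$ is the $T_h\times S_h$
submatrix of $\Sigma_j$.
\end{definition}

Let $R=\prod_{h=1}^4\binom{m_h+a-1}{a}$.

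\begin{theorem}\label{thm:structure}
Consider an $L$-regular model and $\|x\|\le L^{-K_0}$, with $K_0$ sufficiently
large. There are matrices $P^\circ$, $Q^\circ$ and $P_j,Q_j,E_j,F_j$
$(j\in[k])$ with the following properties.
\begin{itemize}
\item[(i)] These matrices, as well as $P$ and $Q$, have norm at most $L^{O(1)}$.
Each $\Theta_j$ has rank $R$, and $\sigma_R(\Theta_j)\ge L^{-O(1)}$.
\item[(ii)] Each of $P-P^\circ$, $Q-Q^\circ$, $P_j-\Theta_j$ and $Q_j-\Theta_j$
has rank at most $R/100$.
\item[(iii)] It holds that $Q^\circ=\sum_jz_jQ_j$, $E_jQ_j=Q_j$, and
\[
E_jP^\circ=P^\circ F_j=z_j^2P_j,\qquad E_jQ^\circ=Q^\circ F_j=z_jQ_j.
\]
\end{itemize}
All of this remains true if the last coordinates of the means are changed
arbitrarily. Such a change does not affect $P_j$, $Q_j$ or $|z_j|$.
\end{theorem}

Lemma~\ref{lem:rank} alone would not suffice for our purposes. Since $k$ may far
exceed $g$, the lower-order terms of all classes together can have rank much
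larger than $R$. Part (iii) keeps these terms apart, at the price of one
correction of small rank for the whole mixture.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $N_{j,H}$ be the sum of the matrices $M_j^\pi$ with $u(\pi)\le t$, and define
\[
P_j=N_{j,12}\otimes N_{j,34},\quad Q_j=N_{j,1234},\quad
P^\circ=\sum_{j,j'}z_jz_{j'}N_{j,12}\otimes N_{j',34},\quad
Q^\circ=\sum_jz_jQ_j.
\]
Put $N=\prod_{h=1}^4m_h^a\le(a!)^4R$. The number of partitions is constant. By
Lemma~\ref{lem:rank}, $P-P^\circ$ and $Q-Q^\circ$ are sums of $O(k^2)$ matrices
of rank at most $Ng^{-t-1}$. By the same lemma and \eqref{eq:top},
$P_j-\Theta_j$ and $Q_j-\Theta_j$ are sums of $O(1)$ matrices of rank at most
$N/g$. As $k^2\le g^t$, all four ranks are $O(R/g)$, which proves (ii).

The third derivatives of $\psi_j$ are bounded by $L^{O(1)}$. After enlarging
$K_0$, we therefore have $\smin\{A_h(x)\}\ge1/(2L)$. In particular,
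$\smin\{\Gamma_{jh}(x)\}^t\ge1/(2L)$, which gives the claims about $\Theta_j$.

Let $J_j$ be the coordinate projection onto the $j$th block of columns of
$A_h(x)$, and set $\Omega_{jh}=A_h(x)J_jA_h(x)^+$, where $+$ denotes the
pseudoinverse. This operator on $(\mathbb C^{T_h})^{\otimes t}$ has norm at most
$L^{O(1)}$. It fixes the columns of $\Gamma_{jh}(x)^{\otimes t}$ and annihilates
those of $\Gamma_{j'h}(x)^{\otimes t}$ for $j'\ne j$. Divide the $T_h$-modes
into $2t+1$ bundles of $t$ modes each, and define
\[
\Pi_{jh}=\sum_{I\subseteq[2t+1],\ |I|>t}\ \bigotimes_{e=1}^{2t+1}
\begin{cases}\Omega_{jh}&\text{if }e\in I,\\
\mathrm{Id}-\Omega_{jh}&\text{if }e\notin I,\end{cases}
\]
where the $e$th factor acts on the $e$th bundle.

Consider a term $M_{j'}^\pi$ with $u(\pi)\le t$ whose modes include level $h$.
Call a bundle intact if all its modes lie in proper pairs. At least $t+1$
bundles are intact. Along an intact bundle, every fibre of the term is a
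multiple of a column of $\Gamma_{j'h}(x)^{\otimes t}$. If $j'\ne j$, then
$\Pi_{jh}$ annihilates the term, because every $I$ with $|I|>t$ contains an
intact bundle. If $j'=j$, then each operator indexed by a set with $|I|\le t$
annihilates the term, because such a set omits an intact bundle. The sum over
all sets $I$ is the identity, so $\Pi_{jh}$ fixes the term.

The $T_h$-modes are row modes for $h=1,3$ and column modes for $h=2,4$. Hence
(iii) holds with
\[
E_j=\Pi_{j1}\otimes\mathrm{Id}\otimes\Pi_{j3}\otimes\mathrm{Id},\qquad
F_j=\mathrm{Id}\otimes\Pi_{j2}^T\otimes\mathrm{Id}\otimes\Pi_{j4}^T.
\]
The remaining norm bounds follow from Lemma~\ref{lem:param}, as all matrices
have $L^{O(1)}$ entries. Finally, the last coordinate of $\mu_j$ enters $\psi_j$
only through $\ii\mu_{jp}x_p$, and no mode involves a derivative in $x_p$. It
thus affects only the argument of the complex number $z_j$.
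\end{proof}

\section{Estimation Procedure}

\subsection{A Singular Value Test}

The pencil $P-\lambda Q$ is singular for every $\lambda$, and its numerical rank
may be unstable. We therefore examine the rank of $Q$ between the approximate
left and right kernels of the pencil. Let $\hat P$ and $\hat Q$ be estimates,
let $\epsilon,\theta>0$, and let $\lambda$ lie in the annulus
$1/(4L)\le|\lambda|\le2$. Put $\hat W=\hat P-\lambda\hat Q$. Let $\hat U$ and
$\hat V$ be the orthogonal projections onto the spans of the eigenvectors of
$\hat W\hat W^*$ and $\hat W^*\hat W$, respectively, with eigenvalue at most
$\epsilon^2$. We \emph{accept} $\lambda$ if
\[
\sigma_{\lceil R/2\rceil}(\hat U\hat Q\hat V)\ge\theta.
\]

\begin{theorem}\label{thm:test}
Take an $L$-regular model and add independent $\mathcal N(0,\rho^2)$ variables,
$1/L\le\rho\le1$, to the last coordinates of the means. Let $\theta=L^{-K_1}$
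and $\epsilon\le L^{-K_2}$ for suitable constants $K_1,K_2$. Fix $x$ with
$\|x\|\le L^{-K_0}$ and $x_p>0$. With probability at least
$1-L^{O(1)}\epsilon/x_p$ over the perturbation, the following holds whenever
$\|\hat P-P\|\le\epsilon^3$ and $\|\hat Q-Q\|\le\epsilon^3$.
\begin{itemize}
\item[(i)] Every $\lambda$ within distance $\epsilon^3$ of some $z_j(x)$ is
accepted.
\item[(ii)] Every accepted $\lambda$ is within distance $L^{O(1)}\epsilon$ of
some $z_j(x)$.
\end{itemize}
The implied constants do not depend on $\epsilon$ or $x$.
\end{theorem}

This and the remaining theorems are proved in the supplementary material. The
perturbation is needed only for (ii). Each class may produce spurious
eigenvalues of small multiplicity. Shifting its mean rotates these values about
the origin, so the spurious values of different classes do not accumulate at one
point.

\subsection{Combining the Tests}\label{sec:procedure}

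Let $\tau=L^{-K_3}$, $\delta=L^{-K_4}$ and $\epsilon=L^{-K_5}$, and take a sample
of size $n=\lceil L^{K_6}\rceil$. Each of $K_3,\ldots,K_6$ is chosen large in
terms of the preceding constants. For $\alpha\in\mathbb N_0^p$ with
$|\alpha|\le r$, let $x^{(\alpha)}=(0,\ldots,0,\tau)+\delta\alpha$. The
procedure has four steps.
\begin{itemize}
\item[(i)] At each $x^{(\alpha)}$, estimate $M_{12}$, $M_{34}$ and $M_{1234}$ by
sample averages, and form $\hat P$ and $\hat Q$.
\item[(ii)] At each $x^{(\alpha)}$, test all points of the annulus that lie on a
square grid of mesh $\epsilon^3$.
\item[(iii)] Pool the accepted values, and join two of them if their distance is
at most $2\delta^{1/2}$. Each connected component represents a class. In
component $j$, let $\hat z_{j\alpha}$ be any value accepted at $x^{(\alpha)}$.
\item[(iv)] Estimate $w_j$ by $\hat w_j=\operatorname{Re}\hat z_{j0}$, and
estimate $E(X^\alpha\mid Y=j)$ by the real part of
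\[
\frac{1}{\hat w_j(\ii\delta)^{|\alpha|}}
\sum_{\alpha'\le\alpha}(-1)^{|\alpha-\alpha'|}\binom{\alpha}{\alpha'}\hat z_{j\alpha'}.
\]
\end{itemize}
The procedure takes $L^{O(1)}$ operations. It is not given $k$, the $s_j$, or
the source distributions.

\begin{theorem}\label{thm:regular}
Take an $L$-regular model and perturb the last coordinates of the means as in
Theorem~\ref{thm:test}. With probability at least $1-1/L$, the procedure finds
$k$ and, up to relabelling of the classes, estimates every $w_j$ and every
$E(X^\alpha\mid Y=j)$ with $|\alpha|\le r$ to within $1/L$.
\end{theorem}

Perturbing the mixing matrices makes a model $L^{O(1)}$-regular with high
probability. This gives our main result.

\begin{theorem}\label{thm:main}
Fix $c\ge1$, $0<\gamma\le1$ and $r\ge2$, and let $L\ge p\ge p_0$. There is an
algorithm that uses $L^{O(1)}$ observations and operations and has the following
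property. For every $L$-smoothed model \eqref{eq:model} with $k\le p^c$ and
$p\le s_j\le p^{2-\gamma}$, it finds $k$ and, up to relabelling, estimates all
weights and all class-specific moments of order at most $r$ to within $1/L$. The
probability of success, over the perturbation and the sample, is at least
$1-1/L$.
\end{theorem}

For example, one may start from $p^{10}$ identical classes with uniform sources
and perturb them with $\rho=p^{-10}$. The classes then overlap almost
completely, yet the cost remains polynomial in $p$.

\subsection{Mixing Matrices}

So far, any number of sources may be Gaussian. Identifying $B_j$ requires
non-Gaussianity, as it does for a single class. By stacking cumulants in the
manner of \citet{SD}, we can let each source depart from Gaussianity at its own
order.

\begin{theorem}\label{thm:mixing}
In the setting of Theorem~\ref{thm:main}, suppose that every source has a
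cumulant of absolute value at least $1/L$ at some order between $5$ and $r$.
Then a randomized algorithm with $L^{O(1)}$ observations and operations also
finds every $s_j$ and estimates every $B_j$ to within $1/L$, up to the order and
signs of its columns, with probability at least $1-1/L$. If it is known that all
$s_j=p$, then orders between $3$ and $r$ suffice.
\end{theorem}

\section{Discussion}

We have shown that smoothed mixtures of polynomially many linear non-Gaussian
models can be learned in polynomial time, without separation and without a
parametric model for the sources. The structural input is the rank bound for
cumulants, which makes the unknown source distributions a low-rank disturbance
of a term determined by second derivatives.

The result concerns computational complexity. The exponents and the threshold
$p_0$ are very large, and we do not propose the procedure for practical use.
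Three cases are not settled here. The first is that of exactly centred classes,
since we use the means to exclude spurious eigenvalues. The second is that of
$p^2$ or more sources per class, where fourth cumulants can have full rank and
Lemma~\ref{lem:rank} no longer applies. The third is that of perturbations that
preserve a sparse causal graph, for which Theorem~\ref{thm:regular} applies only
if regularity can be verified.

\clearpage
\begin{center}
{\Large\bfseries Supplementary material}
\end{center}

\appendix
\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:test}}

We need two preliminary facts. The first confines the approximate eigenvalues of
an arbitrary pencil to a few small discs.

\begin{lemma}\label{lem:discs}
Let $A$ and $B$ be matrices of the same format, with $\rank(B)=q\ge1$, and let
$\epsilon',\theta'>0$. Let $Z$ be the set of $\nu\in\mathbb C$ for which there
are unit vectors $u,v$ with
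\[
\|u^*(A-\nu B)\|\le\epsilon',\qquad\|(A-\nu B)v\|\le\epsilon',\qquad
|u^*Bv|\ge\theta'.
\]
Then $Z$ is covered by at most $q$ closed discs of radius $2q\epsilon'/\theta'$.
\end{lemma}

\begin{proof}
Otherwise $Z$ contains points $\nu_0,\ldots,\nu_q$ whose pairwise distances
exceed this radius. Let $u_e,v_e$ be the associated vectors. Subtracting
$u_e^*(A-\nu_eB)v_f$ from $u_e^*(A-\nu_fB)v_f$ gives
$|\nu_e-\nu_f|\,|u_e^*Bv_f|\le2\epsilon'$. Hence $|u_e^*Bv_f|<\theta'/q$ for
$e\ne f$. The matrix $(u_e^*Bv_f)$ is then strictly diagonally dominant and has
rank $q+1$, a contradiction.
\end{proof}

The second fact concerns the perturbation. It multiplies $z_j(x)$ by
$\exp(\ii\rho x_p\xi_j)$, with independent standard normal $\xi_j$. Modulo
$2\pi$, the angle $\rho x_p\xi_j$ has density at most $1/(\rho x_p)\le L/x_p$.
For $y,y'\in\mathbb C$ and $\zeta>0$, the angles $\omega$ with
$|ye^{\ii\omega}-y'|\le\zeta$ form a set of measure at most $2\pi\zeta/|y|$.
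Consequently,
\begin{equation}\label{eq:phase}
\pr\{|y\exp(\ii\rho x_p\xi_j)-y'|\le\zeta\}\le16\pi L^2\zeta/x_p
\qquad\text{if }|y|\ge1/(8L).
\end{equation}
In what follows, $d=\lceil R/2\rceil$.

\begin{proof}[Proof of part (i)]
Within the $R$-dimensional range of $\Theta_j^*$, consider the vectors $v$ that
are annihilated by the four matrices
\[
(P-P^\circ)F_j,\qquad(Q-Q^\circ)F_j,\qquad P_j-\Theta_j,\qquad Q_j-\Theta_j.
\]
Within the range of $\Theta_j$, consider the vectors $u$ for which $u^*$
annihilates $E_j(P-P^\circ)$, $E_j(Q-Q^\circ)$, $P_j-\Theta_j$ and
$Q_j-\Theta_j$. By Theorem~\ref{thm:structure}(ii), both subspaces have
codimension at most $4R/100$. For such $u$ and $v$,
Theorem~\ref{thm:structure}(iii) gives
\[
(P-z_jQ)F_jv=z_j^2(P_j-Q_j)v=0,\qquad u^*E_j(P-z_jQ)=0,\qquad
u^*E_jQF_jv=z_ju^*\Theta_jv.
\]
By Lemma~\ref{lem:restrict}, the two subspaces contain the columns of matrices
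$U_1$ and $V_1$, each with $d$ orthonormal columns, such that
$\smin(U_1^*\Theta_jV_1)\ge\sigma_R(\Theta_j)$. Put $U=E_j^*U_1/\|E_j\|$ and
$V=F_jV_1/\|F_j\|$. Then $\|U\|,\|V\|\le1$ and
\[
U^*(P-z_jQ)=0,\qquad(P-z_jQ)V=0,\qquad\smin(U^*QV)\ge L^{-O(1)}.
\]
Choose $K_1$ so that the last bound is at least $2\theta$.

Now let $|\lambda-z_j|\le\epsilon^3$. For large $K_2$, both $\|\hat WV\|$ and
$\|U^*\hat W\|$ are at most $(3+\|Q\|)\epsilon^3\le\epsilon^2$. By the definition
of $\hat U$ and $\hat V$, it follows that $\|V-\hat VV\|\le\epsilon$ and
$\|U-\hat UU\|\le\epsilon$. Hence
\[
\sigma_d(\hat U\hat Q\hat V)\ge\smin(U^*\hat U\hat Q\hat VV)
\ge2\theta-\epsilon^3-2\epsilon\|Q\|\ge\theta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of part (ii)]
Let $\lambda$ be accepted. The leading singular vectors of $\hat U\hat Q\hat V$
give matrices $U,V$ with $d$ orthonormal columns such that
\begin{equation}\label{eq:accepted}
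\|U^*(P-\lambda Q)\|\le2\epsilon,\qquad\|(P-\lambda Q)V\|\le2\epsilon,\qquad
\smin(U^*QV)\ge\theta/2.
\end{equation}
By Lemma~\ref{lem:restrict} and Theorem~\ref{thm:structure}(ii), we may pass to
matrices $U,V$ with at least $d-4R/100$ orthonormal columns that satisfy
\eqref{eq:accepted} and annihilate $P-P^\circ$ and $Q-Q^\circ$ from the left and
right, respectively. Then \eqref{eq:accepted} also holds with $P^\circ,Q^\circ$
in place of $P,Q$. Multiply the first expression by $F_j$ on the right and the
second by $E_j$ on the left, and divide by $z_j^2$. With $\nu_j=\lambda/z_j$, we
obtain
\begin{equation}\label{eq:block}
\|U^*(P_j-\nu_jQ_j)\|\le\epsilon',\qquad\|(P_j-\nu_jQ_j)V\|\le\epsilon',
\qquad(j\in[k]),
\end{equation}
for a deterministic $\epsilon'=L^{O(1)}\epsilon$.

Call class $j$ active if $\|U^*Q_jV\|\ge\theta/(4k)$. Since
$U^*Q^\circ V=\sum_jz_jU^*Q_jV$ and $|z_j|\le1$, at least one class is active. We
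show that, outside an event of small probability that does not depend on
$\lambda$ or the estimates, only one is.

Let $Z_j$ be the set in Lemma~\ref{lem:discs} for the pair $(P_j,Q_j)$, with the
above $\epsilon'$ and with $\theta'=\theta/(4k)$. It does not depend on the
perturbation. Fix a cover of $Z_j$ by $L^{O(1)}$ discs of a common radius
$\zeta=L^{O(1)}\epsilon$. For large $K_2$, we have $\zeta\le1/(8L)$. If $j$ is
active, then $\lambda/z_j\in Z_j$ by \eqref{eq:block}. If two classes $j\ne j'$
are active, there are thus centres $\nu$ and $\nu'$ of their covers with
\[
|z_j\nu|\ge1/(8L),\qquad|z_j\nu-z_{j'}\nu'|\le2\zeta.
\]
Condition on $\xi_{j'}$, apply \eqref{eq:phase}, and sum over all pairs of
classes and centres. The probability that such a pair exists is at most
$L^{O(1)}\epsilon/x_p$.

Outside this event, let $j$ be the only active class. The other classes
contribute at most $\theta/4$ in norm to $U^*Q^\circ V$, so
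$\smin(U^*Q_jV)\ge\theta/4$. The rank of $P_j-Q_j$ is at most $2R/100$, which is
less than the number of columns of $V$. Choose a unit vector $y$ with
$(P_j-Q_j)Vy=0$. By \eqref{eq:block},
\[
\epsilon'\ge\|(P_j-\nu_jQ_j)Vy\|=|1-\nu_j|\,\|Q_jVy\|\ge|1-\nu_j|\,\theta/4.
\]
Therefore $|\lambda-z_j|\le4\epsilon'/\theta=L^{O(1)}\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}}

\begin{proof}
There are $L^{O(1)}$ points $x^{(\alpha)}$. Each has norm at most $L^{-K_0}$ and
last coordinate at least $\tau$. Each of the following four events has
probability at least $1-1/(4L)$.
\begin{itemize}
\item[(a)] All perturbed means have entries of absolute value at most $2L$. This
follows from the Gaussian tail bound.
\item[(b)] The values $z_j(x^{(0)})$ are pairwise more than $10\delta^{1/2}$
apart. This follows from \eqref{eq:phase} if $K_4$ is large relative to $K_3$.
\item[(c)] The conclusion of Theorem~\ref{thm:test} holds at every
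$x^{(\alpha)}$. This requires $K_5$ to be large relative to $K_3$.
\item[(d)] At every $x^{(\alpha)}$, the estimates $\hat P$ and $\hat Q$ have error
at most $\epsilon^3$. Indeed, $D\ge16a$ implies that the expected squared
Frobenius error of each estimated $M_H$ is at most $L^{O(1)}/n$. Markov's
inequality gives the claim for large $K_6$.
\end{itemize}
Suppose that all four occur. By (a),
$|z_j(x^{(\alpha)})-z_j(x^{(0)})|\le L^{O(1)}\delta$. By (c) and (d), every
accepted value therefore lies within $L^{O(1)}(\delta+\epsilon)\le\delta^{1/2}$
of some $z_j(x^{(0)})$. Moreover, for every $j$ and $\alpha$, a grid point within
$\epsilon^3$ of $z_j(x^{(\alpha)})$ is accepted. In view of (b), step (iii)
yields exactly $k$ components, and after relabelling,
$|\hat z_{j\alpha}-z_j(x^{(\alpha)})|\le L^{O(1)}\epsilon$.

For the exact values,
\[
\frac1{(\ii\delta)^{|\alpha|}}\sum_{\alpha'\le\alpha}(-1)^{|\alpha-\alpha'|}
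\binom\alpha{\alpha'}z_j(x^{(\alpha')})
=w_jE\bigg\{e^{\ii\tau X_p}\prod_{u=1}^p
\Big(\frac{e^{\ii\delta X_u}-1}{\ii\delta}\Big)^{\alpha_u}\ \bigg|\ Y=j\bigg\}.
\]
The fraction in the product has modulus at most $|X_u|$ and differs from $X_u$
by at most $\delta X_u^2/2$. As $D\ge r+1$, the right-hand side is within
$L^{O(1)}(\tau+\delta)$ of $w_jE(X^\alpha\mid Y=j)$. This includes the case
$\alpha=0$, which concerns $w_j$. Since $w_j\ge1/L$, all estimates in step (iv)
have error at most $L^{O(1)}(\tau+\delta+\epsilon\delta^{-r})$. The implied
constant does not depend on $K_3,K_4,K_5$. Choosing these in turn makes the
error at most $1/L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{lemma}\label{lem:random}
Let $G_1,\ldots,G_\ell$ be $q\times v$ matrices whose entries are independent
normal variables with arbitrary means and variance $\sigma^2$. Let $e\ge1$ be an
integer such that $q'=\lfloor q/e\rfloor\ge v$ and
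$(q'-v+1)^e>(\ell-1)v^e$. For every $\zeta>0$, with probability at least
$1-e\ell v^e\zeta$,
\[
\smin\big(G_1^{\otimes e}\ \cdots\ G_\ell^{\otimes e}\big)
\ge(\ell v^e)^{-1/2}(\sigma\zeta q^{-1/2})^e.
\]
\end{lemma}

\begin{proof}
Choose disjoint sets $I_1,\ldots,I_e\subseteq[q]$ of size $q'$, and keep only the
rows indexed by $I_1\times\cdots\times I_e$. This does not increase $\smin$. A
given column now has the form $y_1\otimes\cdots\otimes y_e$, where $y_f$ is the
restriction to $I_f$ of a column of one matrix $G_j$. Condition on all entries
other than those of $y_1,\ldots,y_e$.

Let $\mathcal Y_f\subseteq\mathbb R^{I_f}$ be the orthogonal complement of the
restrictions of the other $v-1$ columns of $G_j$. The space
$\mathcal Y_1\otimes\cdots\otimes\mathcal Y_e$ is orthogonal to all other columns
coming from $G_j$. Its dimension exceeds $(\ell-1)v^e$, so it contains a unit
tensor $T$ that is also orthogonal to all columns coming from the other
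matrices. We can choose $T$ as a function of the conditioned entries alone.

Contract $T$ with $y_1,\ldots,y_e$ in turn. At step $f$, the current tensor is a
matrix with at most $q$ rows, so its largest singular value is at least
$q^{-1/2}$ times its Frobenius norm. The inner product of $y_f$ with the
corresponding singular vector has absolute value at least $\sigma\zeta$, except
with probability at most $\zeta$. Hence, except with probability $e\zeta$, the
given column has distance at least $(\sigma\zeta q^{-1/2})^e$ from the span of
the others. Take a union bound over the $\ell v^e$ columns. The claim follows
because $\smin$ is at least the smallest of these distances divided by
$(\ell v^e)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a level $h$. Let $B_{j,S}$ and $B_{j,T}$ consist of the rows of the perturbed
matrix $B_j$ in $S_h$ and $T_h$, so that $-\Gamma_{jh}(0)=B_{j,T}B_{j,S}^T$. Apply
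Lemma~\ref{lem:random} with $\ell=e=1$ to $B_{j,S}^T$, which is possible as
$s_j\ge p\ge m_h$. With probability at least $1-1/(20L)$, we have
$\rho^2B_{j,S}B_{j,S}^T\succeq\sigma^2\,\mathrm{Id}$ for all $j$, with a
deterministic $\sigma\ge L^{-O(1)}$.

Condition on matrices $B_{j,S}$ with this property. The rows of the
$\Gamma_{jh}(0)$ are then independent Gaussian vectors with covariance matrices
$\rho^2B_{j,S}B_{j,S}^T$. In distribution, each is the sum of an
$\mathcal N(0,\sigma^2\,\mathrm{Id})$ vector and an independent remainder, on
which we also condition. By \eqref{eq:sizes}, for large $p$,
\[
(\lfloor gm_h/t\rfloor-m_h+1)^t\ge\{g/(2t)\}^tm_h^t>km_h^t.
\]
Lemma~\ref{lem:random} with $\ell=k$ and $e=t$ now gives
$\smin\{A_h(0)\}\ge L^{-O(1)}$ with probability at least $1-1/(20L)$.

Take a union bound over the four levels, and use the Gaussian tail bound for the
entries. We find $L'=L^{O(1)}$, with $L'\ge2L$, such that the model obtained by
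perturbing everything except the last coordinates of the means is $L'$-regular
with probability at least $1-1/(2L)$. The remaining perturbation is independent.
Theorem~\ref{thm:regular}, applied with $L'$, completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mixing}}

We use the stability of tensor decomposition by simultaneous diagonalization
(\citealp[\S2]{BCMV}; see also \citealp{GVX}) in the following form. Let
$T=\sum_{l=1}^su_l\otimes u_l\otimes v_l$ have all dimensions at most $\Lambda$.
Suppose that $(u_1\ \cdots\ u_s)$ has full column rank, that its singular values
and the norms of the $v_l$ lie in $[1/\Lambda,\Lambda]$, and that the lines
spanned by the $v_l$ form pairwise angles of at least $1/\Lambda$. Given $s$ and
the entries of $T$ to within a sufficiently large fixed power of $1/\Lambda$, a
randomized algorithm with running time polynomial in $\Lambda$ finds the $s$
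summands to within $1/\Lambda$, with probability at least $2/3$.

\begin{proof}
Fix a class and drop its index. Let $e=2$, or $e=1$ if it is known that $s=p$.
Write $\kappa_l^{(d)}$ for the $d$th cumulant of source $l$. By
\eqref{eq:cumulants}, stacking the cumulant tensors of orders $2e+1,\ldots,r$
gives
\[
T=\sum_{l=1}^su_l\otimes u_l\otimes v_l,\qquad u_l=b_l^{\otimes e},\qquad
v_l=\big(\kappa_l^{(d)}\,b_l^{\otimes(d-2e)}\big)_{d=2e+1}^r.
\]
Cumulants are polynomials in moments. Theorem~\ref{thm:main}, applied with a
power of $L$ in place of $L$, therefore estimates $T$ to any prescribed inverse
polynomial accuracy, with failure probability at most $1/(3L)$.

We have $s\le\lfloor p/2\rfloor^2$. Applying Lemma~\ref{lem:random} to the
individual columns $b_l$ gives
$\smin(b_1^{\otimes2}\ \cdots\ b_s^{\otimes2})\ge L^{-O(1)}$. If $s=p$, the lemma
also gives $\smin(B)\ge L^{-O(1)}$. These bounds and $\|B\|\le L^{O(1)}$ hold for
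all classes with probability at least $1-1/(3L)$. They imply that the norms of
the $b_l$ and the angles between their lines are at least $L^{-O(1)}$. Taking
tensor powers does not decrease these angles. Considering an order $d$ with
$|\kappa_l^{(d)}|\ge1/L$, we see that $v_l$ has distance at least $L^{-O(1)}$
from the line through any other $v_{l'}$. The above conditions thus hold with
$\Lambda=L^{O(1)}$.

The flattening of $T$ along its first mode has rank $s$, and its $s$th singular
value is at least $\smin(u_1\ \cdots\ u_s)^2\min_l\|v_l\|\ge L^{-O(1)}$. Hence
$s$ is found by thresholding. Run the decomposition $O(\log L)$ times and keep an
output that is close to a majority of the outputs. This succeeds for all classes
with probability at least $1-1/(3L)$. The summands give the directions
$\pm b_l/\|b_l\|$ to any prescribed inverse polynomial accuracy. Finally, the
squared lengths $\|b_l\|^2$ solve the linear system
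\[
\Sigma=\sum_{l=1}^s\|b_l\|^2\,\big(b_l/\|b_l\|\big)^{\otimes2},
\]
whose coefficient matrix has least singular value at least $L^{-O(1)}$. Least
squares therefore recovers them, and hence $B$, to the required accuracy.
\end{proof}

\end{document}
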